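\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\V}{\mathcal V}
\newcommand{\dd}{\mathbf d}

\title{$h$--cobordisms between cyclic covers of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth $h$--cobordism between suitable iterated cyclic covers of two 1--connected complex surfaces with ample canonical bundle is a product if and only if it preserves the Seiberg--Witten invariants. In particular Sullivan's conjecture holds for complete intersection surfaces of general type once two large degrees are appended to both multidegrees.
\end{abstract}

\maketitle

This paper is devoted to the theorem below. For a 1--connected complex projective surface $S$ with ample canonical bundle write $K=kL$, where $L$ is ample and primitive, and put $\nu(S)=(k,L^2,c_2)$. Let $S(m)$ be the $m$--fold cyclic cover of $S$ branched along a smooth curve in $|mL|$. It is a surface of the same kind, so we can iterate and form $S(\dd)$ for a sequence $\dd=(d_1,\dots,d_r)$. All diffeomorphisms preserve orientation.

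\begin{thm}
Let $S$ and $S'$ be 1--connected complex projective surfaces with ample canonical bundle. There is a sequence $\dd$ with the following properties.
\begin{enumerate}
\item[(a)] $S(\dd)$ and $S'(\dd)$ are diffeomorphic if and only if $\nu(S)=\nu(S')$.
\item[(b)] A smooth $h$--cobordism between $S(\dd)$ and $S'(\dd)$ is a product if and only if it preserves the Seiberg--Witten invariants.
\end{enumerate}
If $L$ and $L'$ are very ample, one can take $\dd=(m,e)$ for every $m\ge m_0$ and every $e\ge e_0(m)$, where the bounds depend on $S$ and $S'$.
\end{thm}

An $h$--cobordism from $X$ to $X'$ induces an isometry $\theta\colon H^2(X)\to H^2(X')$. It \emph{preserves the Seiberg--Witten invariants} if $SW_{X'}\circ\theta=SW_X$, where the signs are fixed by orientations of maximal positive subspaces which correspond under $\theta$.

The Theorem is motivated by a question of Kreck. He proved that an $h$--cobordism between closed 1--connected 4--manifolds is determined by $\theta$, so that it is a product exactly when $\theta$ comes from a diffeomorphism \cite{K1}. He asked for a better criterion, and proposed the one in (b). Some restriction on the manifolds is necessary. There are non-diffeomorphic connected sums whose Seiberg--Witten invariants all vanish \cite{Ba}, and these invariants would not see the recently announced exotic 4--spheres (see \cite{V}). The work of Morgan and Szab\'o \cite{MS} and of Ladu \cite{La} goes in the obstructive direction: it bounds the complexity of an $h$--cobordism from below when the invariants differ. Surfaces of general type are the classical test for the other direction. Their Seiberg--Witten invariants record only $\pm K$, and many apparently unrelated surfaces have the same $\nu$.

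Complete intersections are an example. Sullivan's conjecture says that they are classified up to diffeomorphism by the total degree, the Pontryagin classes and the Euler characteristic. In complex dimension at least three it was proved by Kreck and Traving under a divisibility condition on the total degree \cite{K2}, and in complex dimension four it was proved by Crowley and Nagy \cite{CN}. For surfaces of general type these data are equivalent to $\nu$. If $S$ is a complete intersection $X(\mathbf a)$ of multidegree $\mathbf a$, then $S(m,e)=X(\mathbf a,m,e)$. This gives:

\begin{cor}
If two complete intersection surfaces $X(\mathbf a)$ and $X(\mathbf b)$ of general type have the same total degree, Pontryagin class and Euler characteristic, then $X(\mathbf a,m,e)$ and $X(\mathbf b,m,e)$ are diffeomorphic for $m\ge m_0$ and $e\ge e_0(m)$.
\end{cor}

For instance one can take $\mathbf a=(3,3,10,14)$ and $\mathbf b=(2,6,7,15)$, which have the same product, sum and sum of squares. Concatenating copies of $\mathbf a$ and $\mathbf b$ gives arbitrarily many multidegrees with one underlying smooth 4--manifold. To our knowledge no diffeomorphism between complete intersection surfaces of general type with different multidegrees was known.

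For $h$--cobordisms from a surface to itself, the criterion in (b) follows from \cite{K1} wherever the realizable isometries are known, notably for complete intersections \cite{Be,E,EO} and elliptic surfaces \cite{Lo}. The closest earlier work on pairs is by Manetti \cite{Ma} and by Catanese and Wajnryb \cite{CW}, who found diffeomorphisms within special families of abelian covers, and by Auroux \cite{A1}, who classified Lefschetz fibrations up to fibre sum with a universal one. Our observation is that a cyclic cover of high degree contains its own stabilization. We exploit this with Livingston's bordism argument \cite{Li} (see also \cite{DT}) and with the theory of framed mapping class groups \cite{CS,PS,RW}. Lemma \ref{mono} below is an analogue, for curves with boundary, of a monodromy theorem of Banerjee and Salter \cite{BS}. We give a separate proof.

\medskip
\noindent\textbf{Proof of the Theorem.}
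We begin with some reductions. If $B\subset S$ is a smooth ample curve, then $\pi_1(S-B)$ is cyclic, generated by a meridian, and its order is the divisibility of $[B]$ \cite{N}. So the complement of the ramification curve in $S(m)$ is the universal cover of the complement of the branch curve. The ramification curve represents the pullback of $L$, which we again call $L$. Hence $S(m)$ is 1--connected and $L$ remains primitive. The Hurwitz formulas give
$$
\nu(S(m))=\bigl(k+m-1,\ mL^2,\ mc_2+m(m-1)(k+m)L^2\bigr).
$$
Thus $\nu(S)$ and $\nu(S(\dd))$ determine each other. A minimal surface of general type with $b_2^+>1$ has only the basic classes $\pm K$, and its invariant on them is $\pm1$ \cite{FM}. So an isometry from $H^2(S(\dd))$ to $H^2(S'(\dd))$ which preserves the invariants sends $L$ to $\pm L'$, and its existence forces $\nu(S)=\nu(S')$. This proves the ``only if'' statements, and we may assume from now on that $\nu(S)=\nu(S')$.

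We may also assume that $L$ and $L'$ are very ample. For large $\ell$ take six general sections $G_i$ of $\ell L$, which embed $S$, and three general sections $H_j$ of $(\ell+1)L$, which have no common zero. The equations $y_i^\ell=G_i$ and $z_j^{\ell+1}=H_j$ define a smooth iterated cyclic cover. The sections $y_i,z_j$ of $L$ embed it. Indeed $[y:z]$ determines the point of $S$, and a scalar $\lambda$ with $\lambda^\ell=\lambda^{\ell+1}=1$ equals $1$. A tangent vector killed by $[y:z]$ projects to zero on $S$, so it is a multiple of $(y,z)$, and it vanishes because some $y_i^\ell=G_i$ is nonzero. We replace $S$ and $S'$ by these covers, using the same $\ell$.

Next we fix notation for pencils. Let $T$ be one of our surfaces with $L$ very ample, let $d=L^2$, and let $x_0,x_1$ be sections of $L$ spanning a Lefschetz pencil with $\{x_0=0\}$ smooth. Use $x_0,x_1$ as coordinates near each base point and remove a small round ball there. What remains is a Lefschetz fibration over $\CC P^1$, which is the Hopf fibration on each boundary sphere. Its fibre $F$ is compact and has $d$ boundary circles. Split $\CC P^1$ into discs $\D$ and $\D_\infty\ni\infty$, with all critical values in $\D$. Then
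$$
T=W\cup N,
$$
where $W$ is the part over $\D$, and $N$ is the union of $F\times\D_\infty$ and the balls. The inclusion of $W$ in $A=T-\{x_0=0\}$ is a homotopy equivalence. Since $A$ is 1--connected, the vanishing cycles normally generate $\pi_1(F)$. Their classes in the homology of the closed fibre are conjugate up to sign \cite{Lam}, so they are all nonseparating. Trivializing the Hopf bundle over $\D$, we obtain the monodromy group $\Gamma\subset\Mod(F)$. Here mapping classes fix the boundary pointwise.

The section $x_0^k$ of $K$ is a holomorphic volume form on $A$. Dividing it by $d(x_1/x_0)$ gives a 1--form on each smooth fibre, which vanishes to order $k+1$ at the base points and nowhere else. This defines a framing $\varphi$ of $F$ in which the vanishing cycles have winding number zero.

For a compact connected framed surface $R$ with boundary, let $\Mod(R)[\varphi]$ be the stabilizer of the homotopy class rel.\ boundary of the framing. This group depends only on the winding numbers of closed curves. A simple closed curve is \emph{admissible} if it is nonseparating and has winding number zero. The Dehn twist along such a curve preserves the framing, so $\Gamma\subset\Mod(F)[\varphi]$. We use the following results, which hold when the genus of $R$ exceeds a universal constant.

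\begin{enumerate}
\item[(F1)] Let $R$ be the Milnor fibre of $y^m=x^n$, with $m,n$ large, framed so that the vanishing cycles are admissible. Then $\Mod(R)[\varphi]$ is generated by the twists along a distinguished basis of vanishing cycles \cite[Theorem A]{PS}. If $R$ is viewed as the $m$--fold cyclic cover of a disc with $n$ branch points, there is such a basis in which each curve consists of two consecutive lifts of an arc joining two branch points.
\item[(F2)] Let the framed surface $R^+$ be obtained from $R$ by attaching a band. Let $a$ be an admissible curve which runs once through the band and meets $R$ in a nonseparating arc. Then $\Mod(R^+)[\varphi]$ is generated by $\Mod(R)[\varphi]$ and the twist along $a$ \cite[Theorem B and Section 5]{CS}.
\item[(F3)] $\Mod(R)[\varphi]$ acts transitively on admissible curves. It also acts transitively on systems of disjoint arcs with given endpoints and given winding numbers whose complement is connected and of large genus \cite[Section 2]{CS}, \cite{RW}.
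\item[(F4)] $H_2(\Mod(R)[\varphi];\Z)=0$. Indeed, by \cite{RW} this group has in a stable range the homology of a component of $\Omega^2QS^0$. That space has $\pi_1=\pi_3^s=\Z/24$ and $\pi_2=\pi_4^s=0$, so its $H_2$ vanishes.
\end{enumerate}

We also use an elementary fact. If a system of arcs and curves has connected complement of large genus, then there is a system of the same topological type with any prescribed winding numbers. To obtain it, twist along curves of winding number one which cross one member of the system once and miss the others.

The first step is to compute the monodromy after one cover.

\begin{lem}\label{mono}
For large $m$, a Lefschetz pencil in $|L|$ on $T=S(m)$ has monodromy group $\Gamma=\Mod(F)[\varphi]$. This group is generated by the twists along $b_1(F)$ admissible curves.
\end{lem}

\begin{proof}
Fix a Lefschetz pencil $x_0,x_1$ on $S$ such that $\{x_0=0\}$ and $\bar C=\{x_1=0\}$ are smooth. Let $C\subset\bar C$ be its fibre with boundary, and let $\Pi$ be the set of its $d$ base points. Write $T=\{y^m=G\}$ for a general section $G$ of $mL$. The fibre of the pulled back pencil on $T$ is the cyclic cover $F\to C$ branched over the set $Z$ of the $n=md$ zeros of $G$.

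The critical points of this pencil are isolated, though some are degenerate. The Lefschetz pencils close to it form a connected family. So they share one monodromy group $\Gamma$, which contains the local monodromy groups of all these critical points. For the same reason $\Gamma$ is unchanged when $G$ moves through sections with smooth zero set and fixed restriction to $\{x_0=0\}$. Let $\V$ be the set of admissible curves in $F$ whose twists lie in $\Gamma$. It is invariant under $\Gamma$. We find two supplies of curves in $\V$.

\smallskip
(A) \emph{For every embedded arc in $C$ meeting $Z$ exactly in its two endpoints, the union of two consecutive lifts lies in $\V$.}

Consider pairs $(Z_0,Z_\infty)$, where $Z_0$ is a set of $n$ distinct points of $\bar C-\Pi$ and $Z_\infty\ge\Pi$ is a divisor linearly equivalent to $Z_0$. For large $m$ these pairs form a projective bundle over the configuration space. On a Zariski open subset, $Z_\infty$ is reduced and disjoint from $Z_0$, and a function $u$ with divisor $Z_0-Z_\infty$ has simple critical points with distinct values. A path of regular values in $\CC$ from $0$ to a critical value of $u$ then determines a vanishing arc joining two points of $Z_0$. The set of isotopy classes of vanishing arcs is locally constant on this open subset, whose fundamental group maps onto the braid group of $C$. The braid group is transitive on arcs. So every arc is a vanishing arc.

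Apply this to $u=G/(x_0G_1)$, where $G_1$ is a general section of $(m-1)L$. We get a path of sections $G-\tau x_0G_1$ along which the given arc collapses. By Bertini's theorem we can keep their zero sets smooth by adding small sections divisible by $x_0x_1$. At the end of the path the fibre has a singularity $y^m=x^2$, and the curves in question are vanishing cycles of it. This proves (A).

\smallskip
For a loop $c$ in $C-Z$ let $\delta(c)$ be the degree of $G/x_0^m\colon c\to\CC^*$.

\smallskip
(B) \emph{If a simple closed curve $c\subset C-Z$ is isotopic in $C$ to a vanishing cycle of the pencil on $S$, and $\delta(c)=0$, then the lifts of $c$ lie in $\V$.}

Since $G$ does not vanish at the corresponding critical point, some curve $c'$ in this isotopy class has $\delta(c')=0$ and lifts to vanishing cycles. As $c$ is nonseparating, $c=\beta(c')$ for a braid $\beta$. If $\gamma\in H_1(C)$ is the class traced out by $\beta$, then $\delta(c)-\delta(c')=\pm\gamma\cdot c$. So $\gamma\cdot c=0$, and after composing $\beta$ with a braid supported in $C-c'$ we may assume $\gamma=0$. The kernel of the map from the braid group to $H_1(C)=\pi_1(\operatorname{Sym}^nC)$ is generated by half twists along arcs. A half twist lifts to a product of twists along curves as in (A). Thus $\beta$ lifts to an element of $\Gamma$, which proves (B).

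\smallskip
Each boundary circle of $C$ has $\delta=m$. Choose disjoint discs $D_1,\dots,D_d$ in $C$, where $D_i$ meets the $i$th boundary circle in an arc and contains $m$ points of $Z$. Let $C_0$ be the closure of their complement. On $C_0$ the class $\delta$ vanishes on the boundary, so it defines an element of $H^1(\bar C)$. Moving the discs by a braid changes this element by the Poincar\'e dual of the class of the braid. Hence we can arrange that $\delta=0$ on $C_0$.

Identify $C_0$ with $C$ by an isotopy. Fix, independently of $m$, a decomposition of $C_0$ into a disc $D_0$ and bands, such that the $D_i$ are attached to $D_0$. The bands give free generators of $\pi_1(C)$. The union $D$ of $D_0,\dots,D_d$ is a disc containing $Z$. Its preimage $M\subset F$ is the Milnor fibre of $y^m=x^n$, and $F$ is obtained from $M$ by attaching $m$ lifts of each band.

Call a connected subsurface $R\subset F$ of large genus \emph{full} if $\Mod(R)[\varphi]$ maps into $\Gamma$. An admissible curve in a full subsurface lies in $\V$. By (A) and (F1), $M$ is full, and so are its connected subsurfaces of large genus. We must show that $F$ is full.

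A \emph{strand} is a parallel copy of the core of a band of $F$. Consider a union of disjoint oriented simple closed curves, each made alternately of strands and of arcs in $M$. Call it \emph{spread} if these arcs together have connected complement in $M$. A spread curve has a \emph{pattern}, namely its cyclically ordered set of oriented strands. Projecting the strands to $C$ gives a cyclic \emph{word} in the free generators, not necessarily reduced. Below, the number of strands is always bounded independently of $m$, while the genus of $M$ tends to infinity. So all subsurfaces which occur have large genus, and every pattern is realized by an admissible spread curve.

\smallskip
(i) \emph{Whether an admissible spread curve lies in $\V$ depends only on its pattern.}

By (F3) applied to $M$, this holds if the winding numbers of the individual arcs are fixed. It remains to take a spread $v\in\V$ and transfer one unit of winding between two of its arcs $\alpha$ and $\beta$. Choose admissible curves $c_1,c_2\subset M$ such that $c_1$ meets $v$ once, on $\beta$, while $c_2$ misses $v$ and meets $c_1$ once, and such that $M-(v\cup c_1\cup c_2)$ is connected. Remove from $M$ a neighbourhood of $c_1\cup c_2$ and of all arcs of $v$ except $\alpha$. The result $R$ is full. Three applications of (F2) show that a regular neighbourhood of $R\cup v\cup c_1\cup c_2$ is full.

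Now replace $\beta$ by its band sum with $c_2$ along one of the two halves of $c_1$. The two choices leave $\beta$ on opposite sides, and they change its winding number by $+1$ and $-1$. Compensate by replacing $\alpha$ by another nonseparating arc in $R$. The new curve is admissible and spread, and it lies in a full subsurface. This proves (i).

\smallskip
Call a pattern \emph{good} if its admissible spread realizations lie in $\V$.

\smallskip
(ii) \emph{If two disjoint good patterns are cut open at any places and concatenated, the result is good.}

Realize them by disjoint $v,w\in\V$ with $v\cup w$ spread. Let $R$ be $M$ cut along all arcs except the two at the chosen places. By (F2), a regular neighbourhood of $R\cup v\cup w$ is full. It contains an admissible spread realization of the concatenation.

\smallskip
(iii) \emph{Suppose a good pattern has at least three strands, and two consecutive ones are neighbours in the same band with opposite directions. Then deleting these two leaves a good pattern.}

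By (i) we can choose a realization $v$ in which the arc $\alpha$ between these strands has the winding number of a short U--turn. Let $R$ be $M$ cut along the other arcs. Replacing $\alpha$ by the U--turn gives a curve of winding number zero in the full regular neighbourhood of $R\cup v$. Pushing the U--turn through the band isotopes it to a spread curve with the shorter pattern.

\smallskip
Apply (A) to an arc which runs once through the band of a generator $x$. The resulting curves are spread, since $D$ contains further branch points. So two oppositely directed strands in consecutive lifts of this band form a good pattern, with word $xx^{-1}$. By inserting such a pattern with (ii) and cancelling with (iii), we can move any strand of a good pattern to any position in a neighbouring lift of its band. Repeating this, we see that goodness depends only on the word. The good words include every $xx^{-1}$. They are closed under inversion, cyclic permutation, concatenation, and free cancellation to a nonempty word.

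We claim that each curve $c$ of a fixed distinguished system of vanishing cycles on $S$ is represented by a good word independent of $m$. Draw $c$ in $C_0$, crossing the bands parallel to their cores. Since $c$ is nonseparating, we can push a finger from each side of it so that the component of $D-c$ containing $D_1$ is adjacent to both sides of $c$. This fixes the word, and $\delta(c)=0$. Now redraw the arcs of $c$ inside $D$ so as to transfer one branch point from $D_1$ into each other component of $D-c$. This changes $\delta(c)$ by a bounded amount. We restore $\delta(c)=0$ by transferring a bounded number of further points from $D_1$ across $c$ in the appropriate direction. For large $m$, every component of $D-c$ now contains a branch point, and so has connected preimage. A lift of $c$ uses only one of the $m$ lifts of each arc. It is therefore spread, and it lies in $\V$ by (B). This proves the claim.

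These words normally generate $\pi_1(C)$. So each generator $x$ is freely equal to a product of conjugates of them and their inverses. We fix such expressions independently of $m$. The closure properties then show that the word $x$ is good for large $m$. Hence through each band of $F$ there runs a curve of $\V$ which meets $M$ in one nonseparating arc and uses no other band. By (F2), $F$ is full. These curves together with the basis in (F1) are the $b_1(F)$ curves required.
\end{proof}

The second step is to construct the diffeomorphism. Put $T=S(m)$ and $T'=S'(m)$, with $m$ so large that Lemma \ref{mono} applies to both.

\begin{lem}\label{diffeo}
For large $e$ there is a diffeomorphism from $T(e)$ to $T'(e)$ under which $L$ corresponds to $L'$.
\end{lem}

\begin{proof}
Write $T=W\cup N$ and $T'=W'\cup N'$ as above, and let $k$ now refer to $T$. Since $\nu(T)=\nu(T')$, the two pencils have the same genus, the same number of base points, and the same number $r$ of critical points. The framings of $F$ and $F'$ have the same winding numbers on the boundary.

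By \cite{Ka}, these numbers determine a framing up to diffeomorphism and homotopy, unless it induces a spin structure on the closed fibre. In that case the Arf invariant is the only further invariant. This case occurs when $k$ is odd, and then the closed fibre is a characteristic surface. The quadratic form of the framing and Rochlin's form both take the value $1$ on the vanishing cycles, so they agree. Their Arf invariant is $(\sigma(T)-L^2)/8$ modulo $2$ \cite{FK}, which is determined by $\nu(T)$. We can therefore identify $F$ with $F'$ so that the two monodromy groups become the same group $\Gamma=\Mod(F)[\varphi]$. This identification extends to $N=N'$, as a product over $\D_\infty$ and by the identity on the balls.

Choose a disc $\D'\subset\D_\infty-\{\infty\}$ which meets $\D$ in an arc $I$. Choose distinct points $t_1,\dots,t_e$ in its interior and put $P=\prod(x_1-t_ix_0)$. As branch curve $B\in|eL|$ take a small general perturbation of $\{P=0\}$. Up to isotopy, $B$ consists of the fibres $F\times\{t_i\}$ and of one fixed smoothing of $\{P=0\}$ in each ball. So the pair $(N,B)$ is the same for $T$ and $T'$. The cyclic cover is trivial over the 1--connected manifolds $W$ and $W'$. Since $H_1(N-B)$ is generated by $H_1(\partial N)$ and meridians of $B$, the two covers of $N$ are the same manifold $U$. Thus $T(e)$ is the union of $U$ and $e$ copies of $W$, and $T'(e)$ is obtained by replacing each of them by $W'$.

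The preimage of $F\times\D'$ in $U$ is $F\times\Sigma'$, where $\Sigma'$ is the cyclic cover of $\D'$ branched at the $t_i$. It is connected of genus $(e-1)(e-2)/2$, and $F\times\Sigma'$ meets each copy of $W$ in $F\times I$. Let $\Sigma_h$ be a surface of genus $h$ with one boundary circle, which contains $I$, and put
$$
W_h=W\cup_{F\times I}(F\times\Sigma_h).
$$
Define $W'_h$ in the same way. If $e$ is large compared with $h$, any one copy of $W$ can be enlarged to $W_h$ by adding a part of $U$. So it suffices to find $h$ such that $W_h$ and $W'_h$ are diffeomorphic rel.\ boundary, for then we can replace the copies one at a time. The preimage of $\{x_0=0\}$ is not touched by this, so $L$ will correspond to $L'$.

Let $Q$ be a disc with $r$ holes, with base point at an end of $I$. The two monodromies are given by maps $Q\to B\Gamma$ which are surjective on $\pi_1$. On the outer boundary both give the product of the boundary twists of $F$. On corresponding inner boundary circles they give conjugate elements, by (F3). So we may assume that the two maps agree on $\partial Q$. Together they define a map from the double of $Q$ to $B\Gamma$. By (F4) it extends over a compact connected oriented 3--manifold.

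Regard this 3--manifold as a cobordism rel.\ boundary from $Q$ to $Q$. It has a handle decomposition with $h$ one-handles followed by $h$ two-handles. The belt circles of the one-handles map trivially to $\Gamma$. Since $\pi_1(Q)\to\Gamma$ is onto, we can slide the feet of these handles around loops in $Q$ until their core loops map trivially as well. This identifies the middle level with $Q\cup_I\Sigma_h$, carrying the monodromy $\rho$ of $W_h$. The same argument from the other end identifies it with $Q\cup_I\Sigma_h$, carrying the monodromy $\rho'$ of $W'_h$. Filling in the holes, we obtain a diffeomorphism $\psi$ of $\D\cup_I\Sigma_h$ which fixes the boundary, matches the critical values, and carries $\rho$ to $\rho'$.

If we forget the critical values, $\psi$ is isotopic rel.\ boundary to a diffeomorphism supported in $\Sigma_h$. Such a diffeomorphism preserves $\rho$, because $\rho$ is trivial on $\pi_1(\Sigma_h)$. Composing with its inverse, we may assume that $\psi$ is isotopic to the identity rel.\ boundary when the critical values are forgotten.

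A Lefschetz fibration is determined by its monodromy \cite[Chapter 8]{GS}. So $\psi$ lifts to a diffeomorphism $W_h\to W'_h$ which is the identity on the base fibre and is $\psi\times\mathrm{id}$ on $(\D\cup_I\Sigma_h)\times\partial F$. The components of $\operatorname{Diff}(F,\partial F)$ are contractible \cite{ES}, so we can make the lift the identity over the boundary circle of the base. Finally we use the isotopy of $\psi$, in a collar, to make it the identity on the rest of the boundary.
\end{proof}

The last step is to realize isometries. Put $X=T(e)$.

\begin{lem}\label{isom}
For large $e$, every isometry of $H^2(X)$ which fixes $L$ and preserves the orientation of a maximal positive subspace is induced by a diffeomorphism.
\end{lem}

\begin{proof}
The reflection in an embedded sphere of square $-2$ is induced by a diffeomorphism. We use the following theorem of Ebeling \cite[Section 5.3]{E}; see also \cite{Be}. Let an even nondegenerate lattice be spanned by a set $\Delta$ of vectors of square $-2$. Suppose that $\Delta$ is a single orbit of the group generated by its reflections, and that it contains the vanishing cycles of the singularity $x^3+y^3+z^4$. Then this group contains every isometry which acts trivially on the discriminant group and preserves the orientation of a maximal positive subspace.

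An isometry which fixes $L$ acts trivially on the discriminant group of $L^\perp$. So it suffices to find such a set $\Delta\subset L^\perp$ consisting of classes of embedded spheres.

The lattice $L^\perp$ is the image of $H_2(X^\circ)$, where $X^\circ=X-\{x_0=0\}$. Now $X^\circ$ is a hypersurface of degree $e$ in $A\times\CC$. Its closure in the projective cone over $T$ misses the vertex and is transverse to the hyperplane at infinity. By Lefschetz theory, $A\times\CC$ is obtained from $X^\circ$ by attaching 3--cells along vanishing spheres. So the kernel of $H_2(X^\circ)\to H_2(A)$ is spanned by the set $\Delta_0$ of vanishing cycles which arise from varying the terms of lower order in the equation. The discriminant of this family is irreducible, so $\Delta_0$ is a single orbit of its reflection group (compare \cite{Lam}). For large $e$ the family has a member with the singularity $x^3+y^3+z^4$.

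Two vectors of square $-2$ with product $\pm1$ are conjugate under their reflections. It therefore remains to find embedded spheres of square $-2$ in $X^\circ$ whose images span $H_2(A)=H_2(W)$, and each of which has product $\pm1$ with an element of $\Delta_0$. We can then take for $\Delta$ the orbit of $\Delta_0$ under all the reflections obtained.

Fix a base point in $I$. A path $\gamma$ of regular values in $\D$ from the base point to a critical value, embedded or not, determines an oriented vanishing cycle $v_\gamma$ and a thimble class $\tau_\gamma\in H_2(W,F)$, up to a common sign. Let $J\subset H_2(W)$ be spanned by the differences $\tau_\gamma-\tau_{\gamma'}$ for which $v_\gamma$ and $v_{\gamma'}$ are isotopic. We claim that $J=H_2(W)$.

By Lemma \ref{mono} and (F3), every admissible curve $v$ is a vanishing cycle. So it has a well defined thimble class $t(v)\in H_2(W,F)/J$. If $w'$ is the image of $w$ under the twist along $v$, the Picard--Lefschetz formula gives
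$$
t(w')=t(w)\pm(v\cdot w)\,t(v).
$$
Every admissible curve is obtained from one of the $b_1(F)$ curves of Lemma \ref{mono} by repeated twisting along these curves. Hence $H_2(W,F)/J$ is generated by $b_1(F)$ elements. It maps onto $H_1(F)$, which is free of that rank, so this map is an isomorphism. Its kernel is $H_2(W)/J$, and the claim follows.

Choose finitely many differences $\tau_\gamma-\tau_{\gamma'}$ which span $H_2(W)$. For each of them write the path $\gamma^{-1}\gamma'$, up to homotopy, as an embedded arc from a critical value to $I$, followed by simple loops based in $I$, followed by an embedded arc to a critical value. In the description of $X$ from Lemma \ref{diffeo}, the union of $F\times\Sigma'$ and the $e$ copies of $W$ lies in $X^\circ$. It is a Lefschetz fibration over the union of $\Sigma'$ and $e$ copies of $\D$. For large $e$ we can draw each piece of our path in its own copy of $\D$ and join consecutive pieces by disjoint arcs in $\Sigma'$. The result is an embedded arc between two critical values, along which the two vanishing cycles are isotopic. The two thimbles over it form an embedded sphere $s$ of square $-2$, whose image in $H_2(A)$ is $\pm(\tau_\gamma-\tau_{\gamma'})$.

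Finally take an arc which leaves the first critical value parallel to the first piece, and continue it in $\D'$ to $t_1$. Two consecutive lifts of this arc join the same critical value in two copies of $\D$, and give another sphere $s_0$. It is a vanishing cycle of the singularity $z^e=xy$ which appears when $t_1$ moves along the arc to the critical value. So $s_0\in\Delta_0$. We can start the arc for $s$ in the first of these two copies, not use the second, and avoid the arc for $s_0$ in $\Sigma'$. Then the two arcs have just one endpoint in common, and $s\cdot s_0=\pm1$.
\end{proof}

We can now finish. Lemma \ref{diffeo} gives a diffeomorphism from $X=S(m,e)$ to $X'=S'(m,e)$ which matches $L$ with $L'$, and this proves (a). The complex conjugate of $S$ has the same $\nu$ and the same underlying oriented manifold as $S$, with $L$ replaced by $-L$. Applying Lemma \ref{diffeo} to $S$ and its conjugate, and enlarging the bounds if necessary, we get a self-diffeomorphism of $X$ which sends $L$ to $-L$.

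Suppose that an $h$--cobordism from $X$ to $X'$ preserves the Seiberg--Witten invariants, and let $\theta$ be its isometry. Composing $\theta$ with the maps induced by the diffeomorphisms just found, we obtain an isometry of $H^2(X)$ which fixes $L$ and still preserves the invariants. Since $SW_X(K)\ne0$, and since reversing the orientation of a maximal positive subspace changes the sign of $SW_X$, this isometry preserves that orientation. By Lemma \ref{isom} it is induced by a diffeomorphism. So $\theta$ is induced by a diffeomorphism, and by \cite{K1} the $h$--cobordism is a product. \qed

\medskip
We close with two remarks. The first concerns what is left open. The Theorem does not decide whether $S$ and $S'$ are themselves diffeomorphic. For example, the two families of Horikawa surfaces with $\nu=(1,16,116)$ studied in \cite{A2} have diffeomorphic iterated cyclic covers, but our argument says nothing about the surfaces before passing to covers. The bounds $m_0$ and $e_0$ are not explicit. They depend on a derivation showing that $S-\{x_0=0\}$ is 1--connected, on the null-bordism in Lemma \ref{diffeo}, and on the paths in Lemma \ref{isom}. We also do not know whether the diffeomorphic complete intersections of the Corollary are deformation equivalent.

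The second remark concerns the case $S=S'$. Here the Theorem says that the image of the diffeomorphism group of $S(\dd)$ in the isometry group is exactly the stabilizer of the Seiberg--Witten invariants. For complete intersections the isometries of Lemma \ref{isom} come from algebraic monodromy. In general, varying the branch curves fixes every class pulled back from $S$, and it is the spheres $s$ which move these classes. In particular no class pulled back from $S$, apart from the multiples of $L$, has a finite orbit under the diffeomorphisms of $S(\dd)$.

\end{document}
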